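\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Eb}{\bar E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\op}[1]{\|#1\|_{\rm op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ent}{ent}

\title{Phase transitions for boundary estimates in high-dimensional mixed effects logistic regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Maximum likelihood fits of mixed effects logistic regression often return infinite fixed effects, or variance components that are singular or infinite. We determine when this happens for clusters of fixed size and a number $p$ of Gaussian covariates proportional to the sample size $n$. The profile log-likelihood of the variance components converges to an explicit function. Outside a critical case, that function decides whether the estimate exists or escapes to infinity, and it gives a criterion for singular fits. The phase diagram differs in kind from the single curve found by Cand\`es and Sur for ordinary logistic regression. Just below the separation threshold, the estimated variance components are exactly zero, whatever their true value. With a random intercept of large variance, existence is not monotone in $p/n$: as covariates are added, the estimate exists, ceases to exist although the data are not separated, exists again, and finally ceases to exist. In the existence region we also prove asymptotic normality of the fixed effects estimates about rescaled true values, with standard errors that can be computed from the fit.
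\end{abstract}

\section{Introduction}

Mixed effects logistic regression is the standard model for clustered binary responses. It adds normal random effects to the linear predictor, and it is usually fitted by maximum likelihood (ML) after these have been integrated out.

The ML estimate often falls on the boundary of the parameter space. Fixed effects may be infinite, and the variance-covariance matrix of the random effects may be singular or infinite. Chung et al.\ (2013) and Sterzinger and Kosmidis (2022) construct penalties against such estimates. The latter also point out how little is known about recognizing them once random effects are present.

Without random effects the theory is well developed. The ML estimate exists if and only if the data are not separated (Albert and Anderson, 1984). For Gaussian covariates and $p/n\to\kappa$, Cand\`es and Sur (2020) show that separation sets in at a sharp threshold; see Tang and Ye (2020) for other links. Below the threshold the estimator is biased and more variable than classical theory predicts (Sur and Cand\`es, 2019; Zhao et al., 2022). There are parallel results for other convex losses (Koriyama and Bellec, 2025) and for penalized likelihoods (Salehi et al., 2019; Sterzinger and Kosmidis, 2026; Sterzinger, 2026). In finite samples, Lesaffre and Kaufmann (1992) study the multivariate probit model, and Sablica et al.\ (2026) extend the separation criterion to a wide class of models whose latent distribution is held fixed. Sauter and Held (2016) discuss the difficulties caused by clusters with constant responses. To our knowledge, neither a phase transition nor a limit theory with $p/n\to\kappa$ is available for this model with estimated variance components. The log-likelihood is then not concave, and separation is not the only source of infinite estimates.

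We develop that theory for the global maximizer of the exact marginal likelihood. We find the limit of the profile log-likelihood, including its values at infinite variance, and read off from it the existence, the location and the singularity of the estimate. We then establish two phenomena that have no counterpart without random effects. The variance components collapse to zero before the data separate, and existence can be lost and regained as the model grows. The second shows that no condition of separation type can characterize existence in mixed models. Finally, we obtain asymptotically exact tests for individual fixed effects.

The main tool is the Gaussian comparison inequality of Gordon (1988), applied to a primal and a dual problem as in Stojnic (2013) and Thrampoulidis et al.\ (2014). Writing the limit as a convex program over random variables follows Montanari et al.\ (2019) and Koriyama and Bellec (2025). The rotation argument for normality is that of Zhao et al.\ (2022), and the standard errors adapt the observable adjustments of Bellec (2022). The new work lies in controlling the nonconvex problem over the unbounded cone of variance components, and in the analysis at its two ends (Lemmas~\ref{lem:smooth} and~\ref{lem:zero} and the arguments built on them).

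Section~\ref{sec:model} defines the model and Section~\ref{sec:ex} gives a small example. Section~\ref{sec:limit} introduces the limiting profile likelihood, which governs existence (Section~\ref{sec:exist}), zero and infinite variance components (Section~\ref{sec:var}) and inference (Section~\ref{sec:normal}). Section~\ref{sec:end} has concluding remarks. All proofs are in the Appendix.

\section{Mixed effects logistic regression}\label{sec:model}

There are $k$ independent clusters of size $m\ge2$, and $n=km$. With $F(t)=1/(1+e^{-t})$, the responses in a cluster are conditionally independent, and
\begin{align}
Y_{ij}\mid u_i&\sim\text{Bernoulli}\{F(w_{ij}^\top\alpha+x_{ij}^\top\beta+z_{ij}^\top u_i)\},\label{eq:model}\\
u_i&\sim\text N(0,\Sigma)\qquad(i=1,\ldots,k;\ j=1,\ldots,m),\notag
\end{align}
where $\alpha\in\R^d$, $\beta\in\R^p$, and $u_i\in\R^q$ is independent of the covariates. The matrices $W_i,X_i,Z_i$ have rows $w_{ij}^\top,x_{ij}^\top,z_{ij}^\top$, and the true parameters are $\alpha_0,\beta_0,\Sigma_0$. We let $k\to\infty$ under the following conditions.
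\begin{itemize}
\item[A1] The pairs $(W_i,Z_i)$ are independent draws from a fixed distribution with bounded support. The matrix $E(W_i^\top W_i)$ is positive definite, and $P(z_{ij}^\top e=0)=0$ for all $j$ and all $e\ne0$.
\item[A2] The $x_{ij}$ are independent $\text N(0,\Omega)$ vectors, independent of the $(W_i,Z_i)$. The matrix $\Omega$ is positive definite and otherwise arbitrary.
\item[A3] $p=\lceil\kappa n\rceil$ with $\kappa\in(0,1)$, while $m,d,q,\alpha_0,\Sigma_0$ and $\gamma^2=\beta_0^\top\Omega\beta_0$ are fixed.
\end{itemize}
The $w_{ij}$ may include an intercept, treatment indicators and cluster-level covariates. Condition A1 allows a random intercept together with random slopes for covariates that have a joint density. The \emph{random intercept model} has $q=1$, $z_{ij}=1$ and $\Sigma=\sigma^2$.

The ML estimate \emph{exists} if the marginal log-likelihood $\ell(\alpha,\beta,\Sigma)$ attains its supremum over all $\alpha$, $\beta$ and positive semi-definite $\Sigma$. Put $s_{ij}=2y_{ij}-1$. The data are \emph{separated} if some $(\alpha,\beta)\ne0$ has $s_{ij}(w_{ij}^\top\alpha+x_{ij}^\top\beta)\ge0$ for all $i,j$, and \emph{completely separated} if the inequalities can be made strict. We write whp for ``with probability tending to one''.

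\section{Motivating example}\label{sec:ex}

Take a fixed and a random intercept, and two clusters with responses $(1,1)$ and $(0,0)$. The data are not separated. The probabilities of the two patterns add to less than one, so the likelihood is below $1/4$, and it tends to $1/4$ as $\sigma\to\infty$. Hence the ML estimate does not exist. One more cluster with responses $(1,0)$ restores existence, because its likelihood is at most $1/(\sigma\sqrt{2\pi})$.

This may suggest that infinite variance estimates are an accident of small samples. Under \eqref{eq:model} a positive fraction of clusters is \emph{discordant}, that is, contains both responses. With many covariates, however, overfitting can rank the responses correctly within every discordant cluster long before it separates the data. The likelihood then stays positive as $\sigma\to\infty$ with $(\alpha,\beta)$ proportional to $\sigma$, and its limit has to be compared with its values at all finite $\sigma$.

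\section{Limiting profile likelihood}\label{sec:limit}

Write $\beta_0=\gamma b_0$ with $b_0^\top\Omega b_0=1$; if $\gamma=0$, any such $b_0$ will do. Put $D_i=\mathrm{diag}(s_{i1},\ldots,s_{im})$, $S_i=X_ib_0$ and $V_i=D_i(W_i,S_i)$. The distribution of $(V_i,Z_i,D_i)$ does not depend on $n$, and we drop the index $i$ for a generic cluster.

Let $\theta=(A,\tau)\neq(0,0)$, with $A$ a positive semi-definite $q\times q$ matrix and $\tau\ge0$. Define
\begin{equation}\label{eq:loss}
\rho_\theta(\eta)=-\log P(\eta+DZAU+\tau\varepsilon\ge0)\qquad(\eta\in\R^m).
\end{equation}
The inequality is componentwise. The probability is taken only over $U\sim\text N(0,I_q)$ and an independent vector $\varepsilon$ of independent standard logistic variables. We write $\Sigma$ in place of $\theta=(\Sigma^{1/2},1)$, so that $\ell=-\sum_i\rho_\Sigma(\eta_i)$ with $\eta_i=D_i(W_i\alpha+X_i\beta)$. Since $\rho_{t\theta}(t\eta)=\rho_\theta(\eta)$ for $t>0$, the pair $(A,\tau)$ represents $\Sigma=A^2/\tau^2$, and $\tau=0$ represents infinite variance components. The scaled negative profile log-likelihood is
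\[
M_n(\theta)=\inf_{\alpha,\beta}\frac1n\sum_{i=1}^k\rho_\theta(\eta_i).
\]

Let $G\sim\text N(0,I_m)$ be independent of the cluster, and write $\Eb=m^{-1}E$. For $\R^m$-valued functions of the cluster and $G$, put $\ip\xi\zeta=\Eb(\xi^\top\zeta)$, with norm $\|\cdot\|$. The Euclidean and $\ell_1$ norms are $|\cdot|$ and $|\cdot|_1$, and $x_-=\max(-x,0)$ componentwise. Define
\begin{gather}
\cP=\{(\eta,a,r):a\in\R^{d+1},\ r\ge0,\ \|\eta-Va-rG\|\le r\sqrt\kappa\},\qquad
M(\theta)=\inf_{\cP}\Eb\rho_\theta(\eta),\label{eq:M}\\
\kappa_S=\min_a\|(Va+G)_-\|^2\in(0,1/2],\qquad M_\infty=\inf_{\op A=1}M(A,0).\notag
\end{gather}
The value $M_\infty=\infty$ is allowed. Let $e_{\theta,\nu}(x)=\min_\eta\{\rho_\theta(\eta)+|\eta-x|^2/(2\nu)\}$, with minimizer $\prox_{\theta,\nu}(x)$.

\begin{theorem}[Limiting profile likelihood]\label{thm:limit}
Let $\kappa<\kappa_S$. Then $M_n(\Sigma)\overset p\to M(\Sigma)$ for every $\Sigma$. The function $M(\Sigma)$ is finite and continuous, its lower limit as $\op\Sigma\to\infty$ is $M_\infty$, and for every $\theta$
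\begin{equation}\label{eq:minimax}
M(\theta)=\min_{a,\,r\ge0}\ \sup_{\nu>0}\Big\{\Eb e_{\theta,\nu}(Va+rG)-\frac{\kappa r^2}{2\nu}\Big\}.
\end{equation}
For each $\Sigma$, problem \eqref{eq:M} has a unique solution $(\eta,a,r)$, with $r>0$ and with $(a,r)$ continuous in $\Sigma$. There is $\nu>0$ such that $\eta=\prox_{\Sigma,\nu}(Va+rG)$, and $\lambda=-\nabla\rho_\Sigma(\eta)$ and $B=\nabla^2\rho_\Sigma(\eta)$ satisfy
\begin{equation}\label{eq:state}
E(V^\top\lambda)=0,\qquad\nu\|\lambda\|=r\sqrt\kappa,\qquad\Eb\tr\{\nu B(I+\nu B)^{-1}\}=\kappa.
\end{equation}
\end{theorem}

Formula \eqref{eq:minimax} involves $d+3$ scalars and an integral of fixed dimension. When $\Sigma=\Sigma_0=0$ and there is no $W$, equations \eqref{eq:state} are a form of those in Sur and Cand\`es (2019). We write $a(\Sigma)$, $r(\Sigma)$ and so on for the solution, and put
\[
J(\Sigma)=\tfrac12\Eb\{Z^\top D(B-\lambda\lambda^\top)DZ\}.
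\]

\section{Existence of the ML estimate}\label{sec:exist}

\begin{theorem}[Phase transition]\label{thm:main}
If $\kappa>\kappa_S$, then whp the data are completely separated and the ML estimate does not exist. If $\kappa<\kappa_S$, then whp the data are not separated, and the following hold.
\begin{itemize}
\item[(i)] Suppose that $M(\Sigma)<M_\infty$ for some $\Sigma$. Then the ML estimate exists whp. The set $\cK$ of minimizers of $M(\Sigma)$ is nonempty and compact, and the distance from $\hat\Sigma$ to $\cK$ tends to zero in probability. If every element of $\cK$ is positive definite, then $\hat\Sigma$ is positive definite whp. If $J\ne0$ throughout $\cK$, then $\hat\Sigma$ is singular whp.
\item[(ii)] Suppose that $M(\Sigma)>M_\infty$ for all $\Sigma$. Then for every $R$ there is $c>0$ such that whp $\inf_{\op\Sigma\le R}M_n(\Sigma)\ge\inf_\Sigma M_n(\Sigma)+c$. In the random intercept model, whp the ML estimate does not exist.
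\end{itemize}
\end{theorem}

Apart from $\kappa=\kappa_S$, the only case left out is the critical one in which $M$ has a finite minimizer with value exactly $M_\infty$. The threshold $\kappa_S$ is the Cand\`es--Sur formula evaluated at the marginal distribution of one response. What is new is the behaviour below it.

\section{Zero and infinite variance components}\label{sec:var}

One might expect the variance estimates to grow until they become infinite at separation. The opposite is true.

\begin{theorem}[Zero variance components]\label{thm:zero}
Whatever the values of $\Sigma_0$, $\alpha_0$ and $\gamma$, there is $\kappa_0<\kappa_S$ with the following property. For each $\kappa\in(\kappa_0,\kappa_S)$ there is $c>0$ such that whp
\[
M_n(\Sigma)\ge M_n(0)+c\min(\op\Sigma,1)\quad\text{for all }\Sigma.
\]
Hence whp the ML estimate exists, is unique, and is the ordinary logistic regression fit with $\hat\Sigma=0$.
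\end{theorem}

Infinite variance estimates occur at lower dimensions. Let $\bar\kappa_m=(E\max_{j\le m}G_j)^2/m$, so that $\bar\kappa_2=1/(2\pi)$ and $\bar\kappa_3=3/(4\pi)$.

\begin{theorem}[Infinite variance without separation]\label{thm:inf}
Consider the random intercept model, and fix $m,\alpha_0,\gamma$ and the distribution of $W$.
\begin{itemize}
\item[(i)] For every $\sigma_0>0$ and all sufficiently small $\kappa$, whp the ML estimate exists and $\hat\sigma>0$.
\item[(ii)] For every $\kappa\in(0,\bar\kappa_m)$ and all sufficiently large $\sigma_0$, we have $\kappa<\kappa_S$ and $M(\sigma^2)>M_\infty$ for all $\sigma$. Hence whp the data are not separated and the ML estimate does not exist.
\end{itemize}
\end{theorem}

Choose $\kappa_2<\bar\kappa_m$, then $\sigma_0$ large, then $\kappa_1$ near zero, and $\kappa_3$ just below $\kappa_S$ and $\kappa_4$ above it. The three preceding theorems give the following.

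\begin{corollary}[Existence is not monotone]\label{cor}
In the random intercept model with $\sigma_0$ sufficiently large, there are $\kappa_1<\kappa_2<\kappa_3<\kappa_4$ at which the following hold whp.
\begin{center}
\begin{tabular}{lcccc}
\hline
&$\kappa_1$&$\kappa_2$&$\kappa_3$&$\kappa_4$\\\hline
data separated&no&no&no&yes\\
ML estimate exists&yes, $\hat\sigma>0$&no&yes, $\hat\sigma=0$&no\\\hline
\end{tabular}
\end{center}
\end{corollary}

If only the first $\lceil\kappa_1n\rceil$ covariates have nonzero effects, the four nested models are all correctly specified, and whp the four outcomes occur on the same data set. Whenever some linear predictor separates the responses, overall or within clusters, the same predictor is available after covariates are added. By Corollary~\ref{cor}, no property that is inherited by larger models in this way is equivalent to nonexistence of the ML estimate.

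\section{Asymptotic normality of the ML estimator}\label{sec:normal}

If $\hat\Sigma$ is not unique, select it by a measurable rule that depends only on the function $M_n$. Let $\hat\lambda_i=-\nabla\rho_{\hat\Sigma}(\hat\eta_i)$ and $\hat B_i=\nabla^2\rho_{\hat\Sigma}(\hat\eta_i)$ at the fitted $\hat\eta_i$, and let $X$ have row blocks $X_i$. Define $\hat\nu>0$ and $\mathrm{se}_j$ by
\[
\sum_{i=1}^k\tr\{\hat\nu\hat B_i(I+\hat\nu\hat B_i)^{-1}\}=p,\qquad
\mathrm{se}_j^2=\frac{\hat\nu^2(n-p)}{p^2}\,[(X^\top X)^{-1}]_{jj}\sum_{i=1}^k|\hat\lambda_i|^2 .
\]
Put $\mu(\Sigma)=a_{d+1}(\Sigma)/\gamma$, with $\mu=0$ if $\gamma=0$.

\begin{theorem}[Asymptotic normality]\label{thm:normal}
In case (i) of Theorem~\ref{thm:main}, for any sequence of indices $j$ with $n\beta_{0j}^2=O([\Omega^{-1}]_{jj})$,
\[
\{\hat\beta_j-\mu(\hat\Sigma)\beta_{0j}\}/\mathrm{se}_j\overset d\to\mathrm N(0,1).
\]
\end{theorem}

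In particular, $\hat\beta_j/\mathrm{se}_j$ gives an asymptotically exact test of $\beta_{0j}=0$. It needs no knowledge of $\Omega$, $\gamma$, $\alpha_0$ or $\Sigma_0$, and it remains valid when $\hat\Sigma$ is inconsistent or singular.

\section{Concluding remarks}\label{sec:end}

Boundary estimates of variance components are thus the typical outcome over whole ranges of $p/n$, even when the model is correct. The likelihood gaps in Theorems~\ref{thm:main}(ii) and~\ref{thm:zero} are of order $n$. Consider a penalty on $\Sigma$ alone that is bounded above, is finite at positive definite matrices and has a bounded multiplier, such as the Huber penalty of Sterzinger and Kosmidis (2022). The penalized estimate satisfies $M_n(\tilde\Sigma)\le M_n(\Sigma)+O(1/n)$ for each positive definite $\Sigma$, so it still diverges or tends to zero in those two regions. The Jeffreys term of their composite penalty need not be negligible when $p/n\to\kappa$, and our results do not cover it.

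The results assume Gaussian high-dimensional covariates, clusters of equal and fixed size, and the exact likelihood. For random effects other than a single intercept, Theorem~\ref{thm:main}(ii) does not distinguish nonexistence from divergence to infinity. We have not quantified $\kappa_0$ or the size of $\sigma_0$ in Theorem~\ref{thm:inf}. Confidence intervals for nonzero effects would also require an estimate of $\mu$.

\appendix

\section{Preliminaries}

\subsection{Setup}

The letters $c,C$ denote positive constants that may change from line to line, and $\one$ is a vector of ones. We use the uniform law of large numbers (ULLN) for functions that are continuous in a parameter ranging over a compact set and have an integrable envelope. Write $\Eb_nf=n^{-1}\sum_if_i$, with corresponding $\ip\cdot\cdot_n$ and $\|\cdot\|_n$ on $\R^n$.

Choose a $p\times(p-1)$ matrix $Q$ with $Q^\top\Omega Q=I$ and $Q^\top\Omega b_0=0$. Write $\beta=a_{d+1}b_0+Qb$ and $a=(\alpha^\top,a_{d+1})^\top$. Stacking the clusters gives $\eta=Va+Nb$, where $N$ has row blocks $D_iX_iQ$. The entries of $N$ are independent standard normal, and $N$ is independent of the \emph{cluster data} $(V_i,Z_i,D_i)_{i\le k}$.

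Let $g\in\R^n$ and $h\in\R^{p-1}$ be further independent standard normal vectors, and put $\delta_n=|h|/\sqrt n=\sqrt\kappa+O_p(n^{-1/2})$. A function of the generic cluster and $G$ defines a vector in $\R^n$ with independent blocks, by evaluation at cluster $i$ and the block $g_i$. Define
\begin{align*}
\cP_n&=\{(Va+Nb,a,|b|)\},&\cP_n'&=\{(\eta,a,r):r\ge0,\ \|\eta-Va-rg\|_n\le r\delta_n\},\\
\cD_n&=\{\xi:V^\top\xi=0,\ N^\top\xi=0\},&\cD_n'&=\{\xi:V^\top\xi=0,\ \ip\xi g_n+\delta_n\|\xi\|_n\le0\}.
\end{align*}
By the Cauchy--Schwarz inequality, for every $\xi$,
\begin{equation}\label{eq:cs}
\ip\xi\eta_n\le\ip\xi{Va}_n+r(\ip\xi g_n+\delta_n\|\xi\|_n)\quad\text{on }\cP_n',
\end{equation}
and likewise on $\cP$ with $G$ and $\sqrt\kappa$. Let $H_\theta(\lambda)=\inf_\eta\{\rho_\theta(\eta)+\lambda^\top\eta\}$, which is upper semicontinuous. Then
\begin{equation}\label{eq:weak}
M_n(\theta)\ge\Eb_nH_\theta(\xi)\qquad(\xi\in\cD_n).
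\end{equation}

In the random intercept model, a superscript $\tau$ stands for $\theta=(1,\tau)$. Thus $M^0=M_\infty$ and
\begin{equation}\label{eq:rho0}
e^{-\rho^0(\eta)}=\max\{\Phi(t)-\Phi(-t'),0\},\qquad t=\min_{s_j=1}\eta_j,\quad t'=\min_{s_j=-1}\eta_j,
\end{equation}
where $\Phi$ is the standard normal distribution function, with density $\phi$, and an empty minimum is $\infty$. The function $\rho^0$ is finite and continuous on an open set, and infinite elsewhere. On a \emph{concordant} cluster, where all responses agree, $\rho^0(\eta)=-\log\Phi(\min_j\eta_j)$. If $s_1\ne s_2$, finiteness requires $\eta_1+\eta_2>0$. Exchanging two unequal responses $y_1,y_2$ reverses the sign of $(Va)_1+(Va)_2$. So for every $a$,
\begin{equation}\label{eq:P0}
P\{s_1\ne s_2,\ (Va)_1+(Va)_2\le0\}\ge P_0:=E\min_{y\in\{0,1\}}P(Y_1=y,Y_2=1-y\mid W,S)>0.
\end{equation}

\subsection{The cluster likelihood}

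\begin{lemma}\label{lem:loss}
\begin{itemize}
\item[(a)] $\rho_\theta$ is nonnegative, convex, nonincreasing in each coordinate, and lower semicontinuous in $(\theta,\eta)$. Uniformly over clusters and over $\theta$ in a compact set, $\rho_\theta(\eta)\ge c|\eta_-|_1-C$, $\rho_\theta(\one)\le C$, and $\rho_\theta(t\one)\to0$ as $t\to\infty$.
\item[(b)] $e_{\theta,\nu}(x)$ is continuous in $(\theta,\nu,x)$, and $0\le e_{\theta,\nu}(x)\le \rho_\theta(\one)+|x-\one|^2/(2\nu)$.
\item[(c)] $\rho_\Sigma$ is strictly convex, and $-\nabla\rho_\Sigma\in(0,1)^m$. Its derivatives in $\eta$ of orders one to three are bounded by a constant depending only on $m$. They and $\rho_\Sigma$ are continuous in $(\Sigma,\eta)$. At positive definite $\Sigma$, the gradient of $\rho_\Sigma$ in $\Sigma$ is $\frac12Z^\top D(\nabla^2\rho_\Sigma-\nabla\rho_\Sigma\nabla\rho_\Sigma^\top)DZ$.
\end{itemize}
\end{lemma}

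\begin{proof}
(a) Marginals of log-concave functions are log-concave (Pr\'ekopa, 1973), which gives convexity. The event in \eqref{eq:loss} is closed, so Fatou's lemma gives semicontinuity. The vector $DZAU+\tau\varepsilon$ has uniformly exponential tails, and it exceeds $-\one$ with probability bounded away from zero. The bounds follow.

(b) Taking $\eta=\one$ gives the bound, so minimizers are locally bounded, and (a) gives lower semicontinuity. If $\theta_l\to\theta$ and $t>0$, Fatou's lemma gives $\limsup\rho_{\theta_l}(\eta+t\one)\le\rho_\theta(\eta)$. Letting $t\to0$ gives upper semicontinuity.

(c) Here $e^{-\rho_\Sigma(\eta)}=E\prod_jF(\eta_j+s_jz_j^\top u)$ with $u\sim\text N(0,\Sigma)$. The bounds follow from $0<F'<F$ and $|F^{(l)}|\le C_lF$, and the last formula is the heat equation for the normal density. Since $F$ is holomorphic and bounded on a strip around the real axis, $\rho_\Sigma$ is analytic. If it were affine on a segment, it would be affine on a whole line, and hence constant there because it is nonnegative. This contradicts the lower bound in (a).
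\end{proof}

\subsection{Gaussian comparison}

We use Gordon's inequality as stated by Thrampoulidis et al.\ (2014). Let $N,g,h$ have independent standard normal entries, let $\mathcal S,\mathcal U$ be compact, and let $\psi$ be continuous. Then for every $t$,
\[
P\Big[\min_{b\in\mathcal S}\max_{u\in\mathcal U}\{u^\top Nb+\psi(b,u)\}<t\Big]\le2P\Big[\min_{b\in\mathcal S}\max_{u\in\mathcal U}\{|b|g^\top u+|u|h^\top b+\psi(b,u)\}\le t\Big].
\]
The minimum may also run over a compact set of pairs $(b,v)$, with $v$ entering only through $\psi$, and ``$<t$'' may be replaced by ``$\le t$''. To see this, apply the inequality to the vectors $(b,\epsilon v)$ at a level $t'>t$, let $\epsilon\to0$, and then let $t'\downarrow t$.

\begin{lemma}\label{lem:gordon}
Let $\mathcal T$ be a countable union of compact sets, and let $\mathcal C\subset\R^n$ be closed and convex, both determined by the cluster data. Then
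\begin{itemize}
\item[(a)] $P(\mathcal T\cap\cP_n\ne\emptyset)\le2P(\mathcal T\cap\cP_n'\ne\emptyset)$;
\item[(b)] $P(\mathcal T\cap\cD_n\ne\emptyset)\le2P(\mathcal T\cap\cD_n'\ne\emptyset)$;
\item[(c)] $P(\eta\notin\mathcal C\text{ throughout }\cP_n)\le2P(\eta\notin\mathcal C\text{ throughout }\cP_n')$.
\end{itemize}
\end{lemma}

\begin{proof}
Condition on the cluster data. By monotone limits, assume that $\mathcal T$ and $\mathcal C$ are compact. For (a), apply the inequality at $t=0$ to $|Nb-v|=\max_{|u|=1}u^\top(Nb-v)$, minimized over $v=\eta-Va$ and $|b|=r$ with $(\eta,a,r)\in\mathcal T$. The comparison problem is the minimum of $|rg-v|-r|h|$. For (b), apply it to $|N^\top\xi|$, minimized over $\xi\in\mathcal T$ with $V^\top\xi=0$. The comparison problem is the minimum of $|\xi||h|+g^\top\xi$.

For (c), suppose that $\mathcal C$ misses the column space of $(V,N)$. A separating hyperplane shows that $\cD_n$ meets the closed set $\{\xi:\min_{\eta\in\mathcal C}\xi^\top\eta\ge1\}$. If $\cD_n'$ meets that set, then $\eta\notin\mathcal C$ throughout $\cP_n'$ by \eqref{eq:cs}. Now use (b).
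\end{proof}

Every set to which we apply (a) or (b) is closed or is the intersection of a closed and an open set, and so is a countable union of compact sets.

\begin{lemma}\label{lem:coer}
Let $\kappa<\kappa_S$. Then $\Eb|\eta_-|_1\ge c(|a|+r)$ on $\cP$, and whp $\Eb_n|\eta_-|_1\ge c(|a|+r)$ on $\cP_n\cup\cP_n'$.
\end{lemma}

\begin{proof}
Every response pattern has positive conditional probability and $E(V^\top V)$ is positive definite, so $\|(Va)_-\|>0$ for $a\ne0$. This also shows that the minimum defining $\kappa_S$ is attained and positive. Thus $\|(Va+rG)_-\|>r\sqrt\kappa$ on the compact set $\{|a|+r=1,\ r\ge0\}$. By Dini's theorem, there is $K$ such that $\|\min\{(Va+rG)_-,K\}\|\ge r\sqrt\kappa+c$ on that set. The map $t\mapsto\min(t_-,K)$ is 1-Lipschitz. So any triple in $\cP$ with $|a|+r=1$ has $\|\min(\eta_-,K)\|\ge c$, and hence $\Eb|\eta_-|_1\ge c^2/K$. Homogeneity gives the first claim. The ULLN gives the same bound on $\cP_n'$, and Lemma~\ref{lem:gordon}(a) transfers it to $\cP_n$.
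\end{proof}

With Lemma~\ref{lem:loss}(a), this shows that a bound on $\Eb\rho_\theta(\eta)$ or $\Eb_n\rho_\theta(\eta)$ bounds $(a,r)$, uniformly over compact sets of $\theta$. We refer to this as \emph{coercivity}.

\section{Theorem~\ref{thm:limit}}

Throughout this section $\kappa<\kappa_S$. Put $x=Va+rG$ and $\Psi(\theta,a,r)=\inf\{\Eb\rho_\theta(\eta):\|\eta-x\|\le r\sqrt\kappa\}$.

\begin{lemma}\label{lem:psi}
$\Psi(\theta,a,r)=\sup_{\nu>0}\{\Eb e_{\theta,\nu}(x)-\kappa r^2/(2\nu)\}$. The functions $\Psi$ and $M$ are lower semicontinuous, and the infimum in \eqref{eq:M} is attained.
\end{lemma}

\begin{proof}
The functional $f(\eta)=\Eb\rho_\theta(\eta)$ is convex and lower semicontinuous on $L^2$, and hence weakly lower semicontinuous. Balls are weakly compact, so $v(t)=\inf\{f(\eta):\|\eta-x\|^2\le t\}$ is attained for $t\ge0$. Moreover $v$ is proper, convex, nonincreasing and lower semicontinuous. It therefore equals its biconjugate:
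\[
v(\kappa r^2)=\sup_{\nu>0}\inf_t\{v(t)+(t-\kappa r^2)/(2\nu)\}.
\]
The inner infimum is $\Eb e_{\theta,\nu}(x)-\kappa r^2/(2\nu)$, which is continuous in $(\theta,a,r)$ by Lemma~\ref{lem:loss}(b). So $\Psi$ is lower semicontinuous, and coercivity gives the rest.
\end{proof}

\begin{lemma}\label{lem:kkt}
Let $\theta=(\Sigma^{1/2},1)$, or let $\theta=(1,0)$ in the random intercept model with $M_\infty<\infty$. Let $(\eta,a,r)$ solve \eqref{eq:M}. Then $r>0$, and there is $\eta^\circ$ with $\Eb\rho_\theta(\eta^\circ)<\infty$ and $\|\eta^\circ-x\|<r\sqrt\kappa$. There is also $\nu>0$ such that $\eta=\prox_{\theta,\nu}(x)$, and $\lambda=(\eta-x)/\nu\ge0$ satisfies
\begin{equation}\label{eq:kkt}
E(V^\top\lambda)=0,\quad\nu\|\lambda\|=r\sqrt\kappa,\quad\ip\lambda G=-\sqrt\kappa\|\lambda\|,\quad\Eb H_\theta(\lambda)=M(\theta).
\end{equation}
The variables $\eta$, $\lambda$, $\rho_\theta(\eta)$ and $H_\theta(\lambda)$ have moments of all orders.
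\end{lemma}

\begin{proof}
Suppose that $r=0$, so $\eta=Va$. In the first case, the triples $(Va+tG+t\sqrt\kappa\one,a,t)$ lie in $\cP$ for $t\geq0$. The derivative of the objective at $t=0$ is $\sqrt\kappa\ip{\nabla\rho_\Sigma(Va)}\one<0$, a contradiction. In the second case the objective would be infinite, by \eqref{eq:P0}. So $r>0$.

Take $\eta^\circ=\eta+t(x-\eta)$, where $t$ is the largest of $1,1/2,1/4,\ldots$ for which $\rho_\theta(\eta^\circ)\le\rho_\theta(\eta)+1$. This random $t$ exists because $\rho_\theta$ is continuous on an open domain.

The single convex constraint in \eqref{eq:M} can therefore be satisfied strictly. By the Lagrange multiplier theorem (Luenberger, 1969, Section 8.3), the solution minimizes
\[
f(\eta)+\Lambda(\|\eta-Va-rG\|-r\sqrt\kappa)
\]
for some $\Lambda\ge0$, and the second term vanishes at the solution. Since $f(\eta)>0=\inf f$, we have $\Lambda>0$. So $\|\eta-x\|=r\sqrt\kappa>0$, and the norm is differentiable there. Put $\nu=r\sqrt\kappa/\Lambda$. Stationarity in $a$ and $r$ gives the first and third equations of \eqref{eq:kkt}. Stationarity in $\eta$ says that $\eta$ minimizes $f+\|\cdot-x\|^2/(2\nu)$, so $\eta=\prox_{\theta,\nu}(x)$.

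Thus $-\lambda$ is a subgradient of $\rho_\theta$ at $\eta$. This gives $\lambda\ge0$ and $H_\theta(\lambda)=\rho_\theta(\eta)+\lambda^\top\eta$. The first three equations give $\ip\lambda\eta=0$, and hence the fourth. The moments follow from $\rho_\theta(\eta)+\nu|\lambda|^2/2=e_{\theta,\nu}(x)$ and Lemma~\ref{lem:loss}(b).
\end{proof}

\begin{lemma}\label{lem:conv}
\begin{itemize}
\item[(a)] $M_n(\Sigma)\le M(\Sigma)+o_p(1)$ for every $\Sigma$.
\item[(b)] Let $\mathcal B$ be a closed set of triples $(\theta,a,r)$ with $\theta$ in a compact set, and let $t<\inf_{\mathcal B}\Psi$. Then whp $\Eb_n\rho_\theta(\eta)>t$ whenever $(\eta,a,r)\in\cP_n$ and $(\theta,a,r)\in\mathcal B$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Evaluate the solution of \eqref{eq:M} on the sample, with $x=Va+rg$. Then $\|\eta-x\|_n=r\delta_n+o_p(1)$, so moving $\eta$ a distance $o_p(1)$ towards $x$ gives a point of $\cP_n'$. Since $\rho_\Sigma$ is Lipschitz, its objective value is $M(\Sigma)+o_p(1)$. Apply Lemma~\ref{lem:gordon}(c) to the sublevel sets of $\Eb_n\rho_\Sigma$.

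(b) By coercivity we may take $\mathcal B$ compact. By strong convexity of the problem defining $e_{\theta,\nu}$, on $\cP_n'$ we have
\begin{equation}\label{eq:strong}
\Eb_n\rho_\theta(\eta)\ge\Eb_ne_{\theta,\nu}(x)-\frac{r^2\delta_n^2}{2\nu}+\frac{\|\eta-\prox_{\theta,\nu}(x)\|_n^2}{2\nu}\qquad(\nu>0).
\end{equation}
By Lemma~\ref{lem:psi}, each point of $\mathcal B$ has a compact neighbourhood on which $\Eb e_{\theta,\nu}(x)-\kappa r^2/(2\nu)>t$ for a single $\nu$. Take a finite subcover, and apply the ULLN and Lemma~\ref{lem:gordon}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Lemmas~\ref{lem:psi} and~\ref{lem:conv} give \eqref{eq:minimax} and the convergence. For fixed $\eta\in L^2$, $\Eb\rho_\Sigma(\eta)$ is finite and continuous in $\Sigma$. So $M(\Sigma)$ is finite and upper semicontinuous, and hence continuous.

Lower semicontinuity and scale invariance give $\liminf M(\Sigma)\ge M_\infty$. Conversely, restricting \eqref{eq:loss} to $\varepsilon\ge0$ shows that $\rho_{(A,\tau)}\le\rho_{(A,0)}+m\log2$. For $A\ne0$, A1 makes every component of $DZAU$ nondegenerate almost surely, so $\rho_{(A,\tau)}\to\rho_{(A,0)}$ pointwise as $\tau\to0$. Dominated convergence gives $\limsup_{\tau\to0}M(A,\tau)\le M(A,0)$.

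Strict convexity makes the optimal $\eta$ unique. Suppose that both $(a,r)$ and $(a',r')$ accompany it. Their midpoint does too, and the constraint is active at all three. Equality in the triangle inequality gives $\eta-Va-rG=rv$ and $\eta-Va'-r'G=r'v$ for some $v$ with $\|v\|=\sqrt\kappa<1$. Subtracting and taking the inner product with $G$ gives $(r-r')(1+\ip Gv)=0$. So $r=r'$, and then $a=a'$. Continuity of $(a,r)$ follows from uniqueness, coercivity, continuity of $M$ and lower semicontinuity of $\Psi$.

Finally, $\partial\lambda/\partial x=-B(I+\nu B)^{-1}$. Gaussian integration by parts turns the third equation of \eqref{eq:kkt} into the third of \eqref{eq:state}.
\end{proof}

\section{Theorems~\ref{thm:main} and~\ref{thm:normal}}

\subsection{Separation and existence}

Let $a^\circ$ attain $\kappa_S$. If $\kappa>\kappa_S$ and $t>0$ is small, then whp $(\max(Va^\circ+g,t\one),a^\circ,1)\in\cP_n'$. Lemma~\ref{lem:gordon}(c) with $\mathcal C=\{\eta\ge t\one\}$ gives complete separation. The supremum of the likelihood is then one, and it is not attained.

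Now let $\kappa<\kappa_S$. Lemma~\ref{lem:coer} excludes separation. In case (ii), Theorem~\ref{thm:limit} gives $\min_{\op\Sigma\le R}M(\Sigma)>M_\infty=\inf_\Sigma M(\Sigma)$, so the first claim of (ii) follows from Lemma~\ref{lem:conv}. The second is proved in Section~\ref{sec:exact}.

In case (i), let $M_*=\inf_\Sigma M(\Sigma)<M_\infty$. Rescale all parameter values so that $\theta$ lies in the compact set
\[
\Theta=\{(A,\tau):\max(\op A,\tau)=1\}.
\]
The minimizers of $\Psi$ with $\theta\in\Theta$ form a nonempty compact set on which $\tau>0$. Outside any open neighbourhood of that set, the infimum of $\Psi$ exceeds $M_*$. By Lemma~\ref{lem:conv}, for some $\epsilon>0$, whp there are parameter values with $-\ell/n\le M_*+\epsilon$, and all of them lie in the neighbourhood. A small neighbourhood corresponds to a bounded set of $(\alpha,\beta,\Sigma)$, so the ML estimate exists. On the original scale, $(\hat\Sigma,\hat a,\hat r)$, with $\hat r=|\hat b|$, converges in probability to the compact set $\{(\Sigma,a(\Sigma),r(\Sigma)):\Sigma\in\cK\}$.

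For singularity we need averages at the fit. Let $\varphi_\Sigma(\eta)$ be continuous in $\Sigma$, and uniformly bounded and Lipschitz in $\eta$; it may depend on the cluster. We claim that, for $\Sigma'\in\cK$ and $\epsilon>0$, there is a neighbourhood $O$ of $(\Sigma',a(\Sigma'),r(\Sigma'))$ such that whp
\begin{equation}\label{eq:avg}
(\hat\Sigma,\hat a,\hat r)\in O\quad\Longrightarrow\quad\big|\Eb_n\varphi_{\hat\Sigma}(\hat\eta)-\Eb\varphi_{\Sigma'}(\eta(\Sigma'))\big|<\epsilon.
\end{equation}
Use \eqref{eq:strong} with $\nu=\nu(\Sigma')$. At the centre of $O$, the first two terms on the right together converge to $M_*$. Take $O$ compact and small, and $\epsilon'>0$ small. By the ULLN, $\|\eta-\prox_{\Sigma,\nu}(x)\|_n$ is then as small as we wish for all triples in $\cP_n'$ with $(\Sigma,a,r)\in O$ and $\Eb_n\rho_\Sigma(\eta)\le M_*+\epsilon'$. The Lipschitz property, and the ULLN for $\varphi_\Sigma(\prox_{\Sigma,\nu}(x))$, give the bound in \eqref{eq:avg} for all these triples. Lemma~\ref{lem:gordon}(a) transfers it to $\cP_n$, which proves the claim.

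Take for $\varphi$ the matrix in Lemma~\ref{lem:loss}(c). If $J\ne0$ on $\cK$, a finite cover shows that whp $\Eb_n\varphi_{\hat\Sigma}(\hat\eta)\ne0$. This average vanishes at any positive definite maximizer, so $\hat\Sigma$ is singular. \qed

\subsection{Asymptotic normality}

Apply \eqref{eq:avg} to $|\nabla\rho_\Sigma|^2$, and to $\tr\{\nu\nabla^2\rho_\Sigma(I+\nu\nabla^2\rho_\Sigma)^{-1}\}$ at the two values $\nu=(1\pm\epsilon)\nu(\Sigma')$. The average of the trace is strictly increasing in $\nu$. By \eqref{eq:state} and a finite cover, $\hat\nu$ exists whp and
\[
\hat\nu^2\sum_i|\hat\lambda_i|^2\big/(p\hat r^2)\overset p\to1.
\]
Also $[\Omega^{-1}]_{jj}/[(X^\top X)^{-1}]_{jj}\sim\chi^2_{n-p+1}$. Hence $\mathrm{se}_j^2=\{1+o_p(1)\}\hat r^2[\Omega^{-1}]_{jj}/p$, and $\hat r$ is bounded away from zero whp.

Multiplying $N$ on the right by an orthogonal matrix preserves its distribution and the function $M_n$. Given $\hat\Sigma$, the pair $(\hat a,\hat b)$ is unique by strict convexity, so the multiplication only rotates $\hat b$. Thus $\hat b/\hat r$ is uniform on the sphere whenever it is defined. If $\gamma=0$, choose $b_0$ with $b_{0j}=0$; in all cases $nb_{0j}^2=O([\Omega^{-1}]_{jj})$. With $Q_j$ the $j$th row of $Q$,
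\[
\hat\beta_j=\hat a_{d+1}b_{0j}+Q_j\hat b,\qquad|Q_j|^2=[\Omega^{-1}]_{jj}-b_{0j}^2.
\]
It follows that $Q_j\hat b/\mathrm{se}_j\overset d\to\text N(0,1)$. Finally $\hat a_{d+1}-a_{d+1}(\hat\Sigma)=o_p(1)$ and $b_{0j}/\mathrm{se}_j=O_p(1)$. This proves Theorem~\ref{thm:normal}. \qed

\subsection{Nonexistence in the random intercept model}\label{sec:exact}

Convergence of $M_n$ does not exclude a maximizer with $\tau$ positive but tending to zero. The next lemma will show that leaving $\tau=0$ has a cost linear in $\tau$. Let $T(\lambda)$ be the second largest component of $\lambda$ on concordant clusters, and zero on discordant ones. We use
\begin{equation}\label{eq:half}
(1+e^{-y})/2\le e^{-\min(y,1)/4}\qquad(y\ge0).
\end{equation}

\begin{lemma}\label{lem:smooth}
If $\lambda\ge0$ and $\tau|\lambda|\le1/4$, then $H^\tau(\lambda)\ge H^0(\lambda)+\tau T(\lambda)/4-4\tau^2|\lambda|^2$.
\end{lemma}

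\begin{proof}
Let $j,l$ index the two largest components of $\lambda$, and write $T=T(\lambda)$. Then
\[
\rho^0(\eta)+\lambda^\top\eta\ge H^0(\lambda)+T|\eta_j-\eta_l|;
\]
on a concordant cluster, compare $\eta$ with $(\min_i\eta_i)\one$. Since $e^{-\rho^\tau(\eta)}=Ee^{-\rho^0(\eta+\tau\varepsilon)}$, the Cauchy--Schwarz inequality gives
\[
e^{-\rho^\tau(\eta)-\lambda^\top\eta}\le e^{-H^0(\lambda)}\big(Ee^{2\tau\lambda^\top\varepsilon}\big)^{1/2}\big(Ee^{-2T|\eta_j-\eta_l+\tau(\varepsilon_j-\varepsilon_l)|}\big)^{1/2}.
\]
For $|t|\le1/2$ we have $Ee^{t\varepsilon_1}=\pi t/\sin(\pi t)\le e^{2t^2}$, so the first root is at most $e^{4\tau^2|\lambda|^2}$. The density of $\varepsilon_j-\varepsilon_l$ is at most $1/4$, so the absolute value is at least $\tau$ with probability at least $1/2$. By \eqref{eq:half}, the second root is at most $e^{-\tau T/4}$.
\end{proof}

Now let $\lambda\ge0$ and $\eta'$ be random, and let $\tau\le1$. Use the lemma where $\tau|\lambda|\le1/4$, and use $\rho^\tau\ge0$ elsewhere. Since $H^0(\lambda)\le\rho^0(\one)+|\lambda|_1$, we obtain
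\begin{equation}\label{eq:trunc}
\Eb\rho^\tau(\eta')\ge\Eb H^0(\lambda)+\frac\tau4\Eb T(\lambda)-4\tau^2\|\lambda\|^2-\ip\lambda{\eta'}-C(1+\|\eta'\|)R(\tau),
\end{equation}
where $R(\tau)^2=\Eb[(1+|\lambda|)^2;\ \tau|\lambda|>1/4]$ and $C$ depends only on $m$. The same inequality holds for sample averages.

Assume case (ii) of Theorem~\ref{thm:main}, so that $0<M_\infty<\infty$. Take $\eta,a,r,\nu,\lambda,\eta^\circ$ from Lemma~\ref{lem:kkt} at $\theta=(1,0)$. We first check that $\Eb T(\lambda)>0$. If $\phi(t)/\Phi(t)=m$, then on a concordant cluster $-\one$ is a subgradient of $\rho^0$ at $t\one$. So $\lambda=\one$ when $x=(t-\nu)\one$. The claim follows because $\lambda$ is continuous in $x$, and $x$ has full support given the cluster.

\emph{Step 1: the value at $\tau=0$.} By the central limit theorem, $\|\eta-x\|_n-r\delta_n$ and $\Eb_n\rho^0(\eta)-M_\infty$ are $O_p(n^{-1/2})$. A convex combination of $\eta$ and $\eta^\circ$, with weight $O_p(n^{-1/2})$ on $\eta^\circ$, therefore gives a point of $\cP_n'$. By convexity and Lemma~\ref{lem:gordon}(c),
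\[
M_n^0\le M_\infty+O_p(n^{-1/2}).
\]

\emph{Step 2: $Kn^{-1/2}\le\tau\le\tau_0$.} Apply the sample version of \eqref{eq:trunc} to any $(\eta',a',r')\in\cP_n'$ with $\Eb_n\rho^\tau(\eta')\le M_\infty+1$. By coercivity, whp $|a'|+r'+\|\eta'\|_n\le C$. By \eqref{eq:cs}, \eqref{eq:kkt} and the central limit theorem, $\ip\lambda{\eta'}_n\le O_p(n^{-1/2})$ and $\Eb_nH^0(\lambda)=M_\infty+O_p(n^{-1/2})$. The sample version of $R(\tau)^2$ is at most $(4\tau)^4\Eb_n(1+|\lambda|)^6$. So, uniformly over these triples and $\tau\le1$,
\[
\Eb_n\rho^\tau(\eta')\ge M_\infty+c\tau-C\tau^2-O_p(n^{-1/2}).
\]
Fix $\tau_0=\min\{1,c/(2C)\}$ and $\epsilon>0$. By Lemma~\ref{lem:gordon}(a) and Step 1, there is $K$ such that, for large $n$ and with probability at least $1-\epsilon$, we have $M_n^\tau>M_n^0$ throughout this range.

\emph{Step 3: $0<\tau\le Kn^{-1/2}$.} Whp $M_n^0<\infty$, so the column space of $(V,N)$ meets the open domain of the objective. Fenchel's duality theorem (Rockafellar, 1970, Theorem 31.1) then gives $\hat\xi\in\cD_n$ with $\Eb_nH^0(\hat\xi)=M_n^0$. Finiteness of $H^0$ forces $\hat\xi\ge0$. By Lemma~\ref{lem:conv}(b), whp $M_n^0\ge M_\infty-\epsilon_n$ for some constants $\epsilon_n\to0$.

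Consider any $\xi\in\cD_n'$ with $\Eb_nH^0(\xi)\ge M_\infty-\epsilon_n$. Substituting $\eta^\circ$, $t\one$ and $\eta$ in the definition of $H^0$ gives, whp and uniformly in $\xi$,
\begin{align*}
\Eb_nH^0(\xi)&\le C-c\|\xi\|_n,\\
\Eb_nH^0(\xi)&\le\Eb_n\rho^0(t\one)+t\|\xi\|_n,\\
\Eb_nH^0(\xi)&\le M_\infty+o_p(1)+\nu\ip\xi\lambda_n-r\delta_n\|\xi\|_n.
\end{align*}
The first two, with $t$ large, give $c\le\|\xi\|_n\le C$. Since $r\delta_n=\nu\|\lambda\|_n+o_p(1)$, the third gives
\[
\big\|\,\xi/\|\xi\|_n-\lambda/\|\lambda\|_n\big\|_n=o_p(1).
\]
Now $\max_i|\lambda_i|=o_p(\sqrt n)$, and $T$ is Lipschitz and positively homogeneous. Hence whp every such $\xi$ satisfies
\[
\|\xi\|_n\le C,\qquad\max_i|\xi_i|\le\sqrt n/(4K),\qquad\Eb_nT(\xi)\ge c.
\]
By Lemma~\ref{lem:gordon}(b), so does $\hat\xi$. Then \eqref{eq:weak} and Lemma~\ref{lem:smooth} give $M_n^\tau\ge M_n^0+\tau(c/4-4C^2\tau)>M_n^0$ throughout this range.

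\emph{Step 4.} By Lemma~\ref{lem:conv}(b) and Step 1, whp $M_n(\sigma^2)>M_n^0$ for all $\sigma\le1/\tau_0$. As $\epsilon$ was arbitrary, whp this inequality holds for all finite $\sigma$. But $\rho^\tau\to\rho^0$ pointwise, so $\limsup_{\tau\to0}M_n^\tau\le M_n^0$. The infimum of $M_n(\sigma^2)$ is therefore not attained. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Theorem~\ref{thm:zero}}

At $\Sigma=0$ we have $H_0(\lambda)=\sum_j\ent(\lambda_j)$, where $\ent(t)=-t\log t-(1-t)\log(1-t)$.

\begin{lemma}\label{lem:zero}
Let $\lambda\in(0,1)^m$ with $\lambda_j\le1/2$ for some $j$, and put $\sigma_j^2=z_j^\top\Sigma z_j$. Then
\[
H_\Sigma(\lambda)\ge H_0(\lambda)-\tfrac12\lambda^\top DZ\Sigma Z^\top D\lambda+\tfrac1{96}\min(1,\lambda_j\sigma_j,\lambda_j\sigma_j^2).
\]
\end{lemma}

\begin{proof}
The function $\psi_l(t)=F(t)\exp\{\ent(\lambda_l)-\lambda_lt\}$ has maximum one, at the point $t_l$ where $F(-t_l)=\lambda_l$. Shifting the mean of $u\sim\text N(0,\Sigma)$ gives, with $\eta'=\eta+DZ\Sigma Z^\top D\lambda$,
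\[
e^{-\rho_\Sigma(\eta)-\lambda^\top\eta}=\exp\{-H_0(\lambda)+\tfrac12\lambda^\top DZ\Sigma Z^\top D\lambda\}\,E\prod_l\psi_l(\eta_l'+s_lz_l^\top u).
\]
Bound every factor other than the $j$th by one. The second derivative of $-\log\psi_j$ at $t_j+v$ is $F'(t_j+v)\ge\lambda_je^{-|v|}/2$. Integrating twice gives $-\log\psi_j(t_j+v)\ge\lambda_j\min(|v|,v^2)/6$. With probability at least $1/2$, the argument of $\psi_j$ is at least $\sigma_j/2$ away from $t_j$. Apply \eqref{eq:half} with $y=\lambda_j\min(\sigma_j,\sigma_j^2)/24$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
For $\kappa<\kappa_S$, whp the ordinary logistic regression fit exists. Its absolute residuals form a vector $\hat\xi\in(0,1)^n\cap\cD_n$ with $\Eb_nH_0(\hat\xi)=M_n(0)$. Put $t=\|\hat\xi\|_n$.

Let $\zeta=(Va^\circ+G)_-/\sqrt{\kappa_S}$, so that $\|\zeta\|=1$. Every nonzero $\xi\in[0,1]^n\cap\cD_n'$ has
\[
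\delta_n\|\xi\|_n\le-\ip\xi{Va^\circ+g}_n\le\sqrt{\kappa_S}\ip\xi\zeta_n.
\]
Therefore
\[
\big\|\,\xi/\|\xi\|_n-\zeta\big\|_n^2\le2-2\sqrt{\kappa/\kappa_S}+o_p(1).
\]
The fraction of components of $\zeta$ in $[2,3]$ converges to a constant $3f>0$. Also $\|\max(\zeta-\one/t_0,0)\|>0$ for every $t_0>0$, whereas the components of $\xi/\|\xi\|_n$ are at most $1/\|\xi\|_n$. By Lemma~\ref{lem:gordon}(b), for any $t_0\in(0,1/8)$ and all $\kappa$ close enough to $\kappa_S$, whp
\begin{equation}\label{eq:spread}
t\le t_0,\quad\text{and at least $fn$ components of $\hat\xi$ lie in }[t,4t].
\end{equation}

By A1 and compactness of the sphere, $\sup_{|e|=1}P(|z_{ij}^\top e|\le\epsilon)\to0$ as $\epsilon\to0$. Slabs form a Glivenko--Cantelli class. So for some fixed $\epsilon\in(0,1)$, whp every unit vector $e$ has $|z_{ij}^\top e|\le\epsilon$ for at most $fn/2$ pairs $(i,j)$. Given $\Sigma\ne0$, put $\sigma^2=\op\Sigma$ and let $e$ be a leading eigenvector. Then at least $fn/(2m)$ clusters contain an index with $\hat\xi_{ij}\in[t,4t]$ and $z_{ij}^\top\Sigma z_{ij}\ge\epsilon^2\sigma^2$.

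For $\delta\in(0,1]$ let $t'=\min(t,\delta/\sigma)$. Apply \eqref{eq:weak} to $(t'/t)\hat\xi$ and use Lemma~\ref{lem:zero} on these clusters. On the other clusters use the lemma without its last term, which holds by the same proof. This gives
\[
M_n(\Sigma)\ge\Eb_nH_0\{(t'/t)\hat\xi\}+t'\{c_1\min(\sigma,\sigma^2)-C_1\sigma^2t'\},
\]
where $c_1,C_1$ do not depend on $\Sigma,\delta,t_0$ or $\kappa$. Take $\delta=\min\{1,c_1/(2C_1)\}$. Then choose $t_0\le\delta$ with $\ent(t_0)\le c_1\delta/4$, and finally choose $\kappa_0$ so that \eqref{eq:spread} holds. Since $\sigma^2t'\le\delta\min(\sigma,\sigma^2)$, the last term is at least $c_1t'\min(\sigma,\sigma^2)/2$.

Jensen's inequality gives $M_n(0)\le\ent(t)\le c_1\delta/4$. It also shows that $t$ is bounded away from zero whp, because $M_n(0)\to M(0)>0$. If $t'=t$, we obtain $M_n(\Sigma)\ge M_n(0)+c\min(\sigma^2,1)$. If $t'<t$, then $\sigma>1$ and $M_n(\Sigma)\ge c_1\delta/2\ge M_n(0)+c_1\delta/4$.
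\end{proof}

\section{Theorem~\ref{thm:inf}}

\subsection{Small $\kappa$}

Suppose that a triple in $\cP$ has $\Eb\rho^0(\eta)<\infty$. By \eqref{eq:P0} it has $r>0$. On the event in \eqref{eq:P0}, which is independent of $G$, we have $(\eta-x)_1+(\eta-x)_2>-r(G_1+G_2)$. Hence $\kappa r^2\ge\|\eta-x\|^2\ge r^2P_0/(2m)$. So $M_\infty=\infty$ when $\kappa<P_0/(2m)$.

For $\kappa\le\kappa_S/2$, the values $r(0)$ are uniformly bounded, by coercivity at $\kappa_S/2$ and $M(0)\le\log2$. The Lipschitz property and Jensen's inequality then give
\[
M(0)\ge\min_a\Eb\rho_0(Va)-C\sqrt\kappa,
\]
where $\rho_0$ is the loss at $\Sigma=0$. On the other hand $M(\sigma_0^2)\le\Eb\rho_{\sigma_0^2}(Va_0)$, with $a_0=(\alpha_0^\top,\gamma)^\top$. Given $(W,S)$, the true responses are positively correlated, while under $\Sigma=0$ they are independent. By the information inequality, $\Eb\rho_{\sigma_0^2}(Va_0)$ is strictly below the minimum above, which is attained. Thus $0\notin\cK$ for small $\kappa$, and Theorem~\ref{thm:main}(i) proves part (i). \qed

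\subsection{Large $\sigma_0$}

Fix $\kappa<\bar\kappa_m$, and put $\omega=1/\sigma_0$ and $L=\log\sigma_0$. Constants in this subsection do not depend on $\sigma_0$, which is taken large. The distributions of $\op V$ and $|Va|$ do not depend on $\sigma_0$ either.

Let $P_+$ and $P_-$ be the probabilities, given $(W,S)$, that all responses are one and that all are zero. With $\tilde\eta=W\alpha_0+\gamma S$ we have $P_\pm=E_\varepsilon\Phi\{\omega\min_j(\pm\tilde\eta_j+\varepsilon_j)\}$, so $E|P_\pm-1/2|\le C\omega$. Hence a cluster is discordant with probability at most $C\omega$. Restricting to $|u|\le1$ shows that $P_0\ge c\omega$ in \eqref{eq:P0}.

\emph{Step 1: a lower bound.} Let $\chi=\min(P_+,P_-)/P_\pm$ on the two kinds of concordant cluster, and $\chi=0$ on discordant ones. Then $0\le\chi\le1$, $E(1-\chi)\le C\omega$ and $E(\chi V\mid W,S)=0$. Let $v$ be the probability vector that spreads mass $\epsilon$ evenly over the $m$ indices and puts the rest on the index of the smallest component of $G$. Then
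\[
\ip{\chi v}{Va}=0,\qquad\|\chi v\|\le m^{-1/2},\qquad-\ip{\chi v}G=(1-\epsilon)E(\chi)\sqrt{\bar\kappa_m/m}.
\]
For a small fixed $\epsilon>0$, the last quantity exceeds $\sqrt{\kappa/m}+c$. It is also at most $m^{-1/2}\|(Va+G)_-\|$ for every $a$, so $\kappa<\kappa_S$. By \eqref{eq:cs}, $\ip{\chi v}\eta\le-cr$ on $\cP$.

We claim that for each $\theta\in\Theta$ there is $\Lambda_\theta\ge c$ such that, on concordant clusters,
\begin{equation}\label{eq:point}
\rho_\theta(\eta)+\Lambda_\theta v^\top\eta\ge\log2+c\tau\quad\text{for all }\eta.
\end{equation}
Let $\Lambda=\sqrt{2/\pi}$. Since $-\log\Phi(t)+\Lambda t\ge\log2+c\min(t^2,1)$ and $v_j\ge\epsilon/m$,
\begin{equation}\label{eq:point0}
\rho^0(\eta)+\Lambda v^\top\eta\ge\log2+c\min(|\eta|^2,1).
\end{equation}
Lemma~\ref{lem:smooth} now gives \eqref{eq:point} with $\Lambda_\theta=\Lambda$ for $\tau$ below some $\tau_1\in(0,1)$.

For $\tau\ge\tau_1$, let $F_\theta$ be the log-concave distribution function of $AU+\tau\varepsilon_1$, and take $\Lambda_\theta=2F_\theta'(0)$. The left side of \eqref{eq:point} equals
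\[
\sum_jv_j\{\Lambda_\theta\eta_j-\log F_\theta(\eta_j)\}+\sum_jv_j\{\rho_\theta(\eta)+\log F_\theta(\eta_j)\}.
\]
The first sum is at least $\log2$, and it tends to infinity with $|\eta|$, uniformly in these $\theta$. The second is continuous and strictly positive, because $m\ge2$. Compactness proves the claim.

Multiplying \eqref{eq:point} by $\chi$ and taking expectations gives
\begin{equation}\label{eq:low}
\Eb\rho_\theta(\eta)\ge m^{-1}\log2-C\omega+c(\tau+r)\quad\text{on }\cP.
\end{equation}
When $\tau=0$, \eqref{eq:point0} allows us to add $cE\min(|\eta|^2,1)$ to the right side.

\emph{Step 2: an upper bound.} Let $\eta^*=\omega G$ on concordant clusters and $\eta^*=c'\sqrt\omega\,\one$ on discordant ones. For a small constant $c'$ we have $\|\eta^*-\omega G\|\le\omega\sqrt\kappa/2$. By \eqref{eq:rho0},
\begin{equation}\label{eq:up}
M_\infty\le\Eb\rho^0(\eta^*)\le m^{-1}\log2+C\omega L.
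\end{equation}

\emph{Step 3: the solution at $\tau=0$.} Take $\eta,a,r,\nu,\lambda$ from Lemma~\ref{lem:kkt} at $\theta=(1,0)$. By \eqref{eq:kkt},
\[
M_\infty\le\Eb\rho^0(\eta^*)+\ip\lambda{\eta^*}\le\Eb\rho^0(\eta^*)-\omega\sqrt\kappa\|\lambda\|/2,
\]
and $M_\infty\le\Eb\rho^0(t\one)+t\|\lambda\|$ for all $t>0$. With \eqref{eq:low} and \eqref{eq:up}, these give $c\le\|\lambda\|\le CL$.

The same two bounds give $r+E\min(|\eta|^2,1)\le C\omega L$. Since $\|\eta-Va\|\le2r$ and $E\min(|Va|^2,1)\ge c\min(|a|^2,1)$, it follows that
\[
|a|+\|\eta\|\le C\sqrt{\omega L},\qquad\nu=r\sqrt\kappa/\|\lambda\|\le1.
\]

Next we bound $\nu$ from below. The event $\{s_1\ne s_2,\ x_1+x_2\le0\}$ has probability at least $P_0/2\ge c\omega$. On it, with $t,t'$ as in \eqref{eq:rho0}, we have $0<t+t'\le\eta_1+\eta_2\le\nu|\lambda|_1$. Differentiating $\rho^0$ along $\one$ gives
\[
|\lambda|_1=\frac{\phi(t)+\phi(t')}{\Phi(t)-\Phi(-t')}.
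\]
If $t+t'\le1$, this is at least $1/\{2(t+t')\}$. Otherwise $|\lambda|_1\ge1/\nu$. In both cases $\nu|\lambda|_1^2\ge1/2$. Thus $\|\lambda\|^2\ge c\omega/\nu$, and $\nu\ge c\omega/L^2$.

Comparing $\eta$ with $\sqrt\nu\,\one$ in the definition of $e_{\theta,\nu}(x)$ gives $\nu|\lambda|^2/2\le CL+|x|^2/\nu$. Hence
\begin{equation}\label{eq:tail}
|\lambda|\le C\omega^{-1/2}L^{5/2}\,\Gamma,\qquad\Gamma=1+\op V+|G|.
\end{equation}

\emph{Step 4: $\Eb T(\lambda)\ge c$.} On concordant clusters $|\lambda|_1=(\phi/\Phi)(\min_j\eta_j)$. This is within $|\eta|$ of $\Lambda$, because $\phi/\Phi$ is 1-Lipschitz. Let $\tilde\lambda_j$ be $\lambda_j$ clipped to $[t_1,\Lambda-t_1]$, for a small $t_1>0$. Then $|\lambda_j-\tilde\lambda_j|\le t_1+|\eta|$ on these clusters. Discordant clusters contribute at most $C\sqrt\omega L$ to $|E(G^\top\lambda)|$.

As a function of $G$, $\lambda$ is Lipschitz with constant $r/\nu=\|\lambda\|/\sqrt\kappa$. Gaussian integration by parts, applied to $\tilde\lambda_j$, therefore gives
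\[
m\sqrt\kappa\|\lambda\|=-E(G^\top\lambda)\le C(t_1+\sqrt\omega L)+\frac{\|\lambda\|}{\sqrt\kappa}\sum_jP(\text{concordant},\ t_1<\lambda_j<\Lambda-t_1).
\]
Since $\|\lambda\|\ge c$, for a small fixed $t_1$ one of these probabilities is at least $\kappa/2$. On the corresponding event, if $|\eta|\le t_1/2$, the other components of $\lambda$ add to at least $t_1/2$, so $T(\lambda)\ge t_1/(2m)$. As $P(|\eta|>t_1/2)\le C\omega L$, the claim follows.

\emph{Step 5: conclusion.} Suppose that $M(\theta)\le M_\infty$ for some $\theta\in\Theta$ with $\tau>0$, and let $(\eta',a',r')$ attain $M(\theta)$. By \eqref{eq:low} and \eqref{eq:up}, $\tau+r'\le C\omega L$, so $\theta=(1,\tau)$. Lemma~\ref{lem:loss}(a) gives $\Eb|(Va')_-|_1\le C$. By the properties of $\chi$,
\[
\Eb|(Va')_-|_1\ge\Eb\{\chi|(Va')_-|_1\}=\tfrac12\Eb\{\chi|Va'|_1\}\ge c|a'|.
\]
Hence $\|\eta'\|\le C$.

Since $\tau\le C\omega L$, \eqref{eq:tail} gives $|\lambda|\le\tau^{-2/3}\Gamma$. All moments of $\Gamma$ are finite and free of $\sigma_0$, so
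\[
R(\tau)^2\le C\tau^{-4/3}E[\Gamma^2;\ \Gamma>\tau^{-1/3}/4]\le C\tau^4.
\]
Also $\ip\lambda{\eta'}\le0$, by \eqref{eq:cs} and \eqref{eq:kkt}. Inequality \eqref{eq:trunc} and Steps 3 and 4 now give
\[
M(\theta)\ge M_\infty+\tau(c-C\tau L^2)\ge M_\infty+\tau(c-C\omega L^3)>M_\infty,
\]
a contradiction. So $M(\sigma^2)>M_\infty$ for all $\sigma$, and Theorem~\ref{thm:main}(ii) proves part (ii). \qed

\section*{References}
\begin{small}
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Albert, A. and J. A. Anderson (1984). On the existence of maximum likelihood estimates in logistic regression models. \emph{Biometrika} 71, 1--10.

Bellec, P. C. (2022). Observable adjustments in single-index models for regularized M-estimators. arXiv:2204.06990.

Cand\`es, E. J. and P. Sur (2020). The phase transition for the existence of the maximum likelihood estimate in high-dimensional logistic regression. \emph{Annals of Statistics} 48, 27--42.

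Chung, Y., S. Rabe-Hesketh, V. Dorie, A. Gelman, and J. Liu (2013). A nondegenerate penalized likelihood estimator for variance parameters in multilevel models. \emph{Psychometrika} 78, 685--709.

Gordon, Y. (1988). On Milman's inequality and random subspaces which escape through a mesh in $\R^n$. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Mathematics 1317, 84--106. Springer.

Koriyama, T. and P. C. Bellec (2025). Phase transitions for the existence of unregularized M-estimators in single index models. arXiv:2501.03163.

Lesaffre, E. and H. Kaufmann (1992). Existence and uniqueness of the maximum likelihood estimator for a multivariate probit model. \emph{Journal of the American Statistical Association} 87, 805--811.

Luenberger, D. G. (1969). \emph{Optimization by Vector Space Methods}. Wiley.

Montanari, A., F. Ruan, Y. Sohn, and J. Yan (2019). The generalization error of max-margin linear classifiers: High-dimensional asymptotics in the overparametrized regime. arXiv:1911.01544.

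Pr\'ekopa, A. (1973). On logarithmic concave measures and functions. \emph{Acta Scientiarum Mathematicarum} 34, 335--343.

Rockafellar, R. T. (1970). \emph{Convex Analysis}. Princeton University Press.

Sablica, L., K. Hornik, and T. Rusch (2026). The geometry of existence and uniqueness of maximum likelihood estimation in categorical response models. arXiv:2610.08100.

Salehi, F., E. Abbasi, and B. Hassibi (2019). The impact of regularization on high-dimensional logistic regression. \emph{Advances in Neural Information Processing Systems} 32.

Sauter, R. and L. Held (2016). Quasi-complete separation in random effects of binary response mixed models. \emph{Journal of Statistical Computation and Simulation} 86, 2781--2796.

Sterzinger, P. (2026). Proportional-limit asymptotics for Diaconis--Ylvisaker-penalised logistic regression with fitted intercept. arXiv:2609.09831.

Sterzinger, P. and I. Kosmidis (2022). Maximum softly-penalized likelihood for mixed effects logistic regression. arXiv:2206.02561.

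Sterzinger, P. and I. Kosmidis (2026). Diaconis--Ylvisaker prior penalized likelihood for $p/n\to\kappa\in(0,1)$ logistic regression. \emph{Biometrika} 113, asag014.

Stojnic, M. (2013). Meshes that trap random subspaces. arXiv preprint.

Sur, P. and E. J. Cand\`es (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. \emph{Proceedings of the National Academy of Sciences} 116, 14516--14525.

Tang, W. and Y. Ye (2020). The existence of maximum likelihood estimate in high-dimensional binary response generalized linear models. arXiv:1908.06208.

Thrampoulidis, C., S. Oymak, and B. Hassibi (2014). The Gaussian min-max theorem in the presence of convexity. arXiv:1408.4837.

Zhao, Q., P. Sur, and E. J. Cand\`es (2022). The asymptotic distribution of the MLE in high-dimensional logistic models: Arbitrary covariance. \emph{Bernoulli} 28, 1835--1861.
\end{small}

\end{document}
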